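\documentclass[a4paper]{amsart}

\usepackage{amssymb}

\newtheorem*{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{introex}{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{step}{Step}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\hX}{\widehat{X}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
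\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Small Codimension and Automorphisms]
      {Small Codimension and \\ Infinite Automorphism Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth nondegenerate complex projective variety of
codimension $c \ge 2$ and dimension $n \ge 3c-2$ has only finitely
many automorphisms.
For varieties with an infinite automorphism group, this establishes
Hartshorne's conjecture on complete intersections with the constant
$3/4$ in place of~$2/3$.
In codimension at most four, we reach the conjectured bound.
\end{abstract}

\maketitle

\section*{Introduction}

We prove that smooth projective varieties of small codimension
have finite automorphism groups, apart from linear spaces and quadrics.
Consider a smooth complex subvariety $X \subset \PP^N$ of dimension
$n$ and codimension~$c$.
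Hartshorne~\cite{Ha} conjectured that $X$ is a complete intersection
as soon as $n > 2N/3$, i.e.\ $n \ge 2c+1$.
A smooth complete intersection of dimension at least three has
a finite automorphism group unless it is a linear space or a quadric,
see Matsumura and Monsky~\cite{MM} for hypersurfaces and
Benoist~\cite{Be} for the general case.
Thus, the conjecture predicts the same for all varieties in its range.
We confirm this prediction for $n \ge 3c-2$, with no assumption
on the degree of $X$, on its equations, or on the type of its
automorphisms.

To our knowledge, the conjecture itself is open even when $2/3$
is replaced with any larger constant below one.
It is known if the degree is very small compared to~$N$, by
work starting with Barth and Van de Ven~\cite{BV}, and if $X$ is
defined by few equations or by equations of low degree, see
Faltings~\cite{Fa} and Bertram, Ein and Lazarsfeld~\cite{BEL}.
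For varieties cut out by quadrics, Landsberg~\cite{Lan} treated
a range close to ours, and Ionescu and Russo~\cite{IR} obtained the
full conjecture by studying the lines through a point.
Group actions have been used for the companion problem on
vector bundles.
Kaneyama~\cite{Ka} and Klyachko~\cite{Kl} showed that bundles of
rank less than $N$ on $\PP^N$ split if they are equivariant under
the maximal torus, and Ilten and S\"u{\ss}~\cite{IS} extended this
to subtori whose dimension exceeds the rank.
In the present paper, a single one-parameter group suffices in every
codimension, and it may as well be additive.

Our results are phrased in terms of one integer.
Suppose that $X$ spans $\PP^N$ and that $n \ge c+2$ holds.
Then the Picard group of $X$ is generated by $\cO_X(1)$, and
the {\em coindex\/} $\kappa$ of $X$ is defined by
$$
\omega_X \; \cong \; \cO_X(\kappa-n-1).
$$
In other words, the twisted normal bundle $\cQ := \mathcal{N}_X(-1)$,
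which is globally generated of rank $c$, has determinant $\cO_X(\kappa)$.
We restrict $\cQ$ to two kinds of rational curves.
On a general orbit of a one-parameter group, the action bounds the
degree of~$\cQ$; this gives $\kappa < c$ unless $X$ is a quadric,
see Theorem~\ref{upper}.
Then $\cQ$ has a trivial summand on every line of $X$, which means that
some hyperplane is tangent along the whole line.
Zak's theorem on tangencies limits how often this can happen, and we
obtain $n \le 2\kappa + c - 1$, see Theorem~\ref{lower}.

\begin{introex}
The Grassmannian $X = \Gr(2,5) \subset \PP^9$ has $n=6$, $c=3$ and
$\kappa = 2$.
Scaling one coordinate of $\C^5$ defines a $\C^*$-action on $X$ whose
nontrivial orbit closures are lines, and on each line $\ell \subset X$
one has
$$
\cQ \vert_\ell \; \cong \; \cO_\ell(1) \oplus \cO_\ell(1) \oplus \cO_\ell.
$$
The hyperplane given by the last summand is tangent to $X$ along a
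plane containing~$\ell$.
Both $\kappa \le c-1$ and $n \le 2\kappa+c-1$ are equalities here.
\end{introex}

Combining the two estimates leads to the following, see
Theorem~\ref{finite} and Corollary~\ref{hartshorne}.

\begin{introthm}
Let $X \subset \PP^N$ be a smooth variety of dimension $n \ge 3$ and
codimension $c$ having infinitely many automorphisms.
Suppose that $n \ge 3c-2$ holds, or that $c \le 4$ and $n \ge 2c+1$ hold.
Then $X$ is a linear subspace or a quadric hypersurface in a linear
subspace. In particular, $X$ is a complete intersection.
\end{introthm}

The condition $n \ge 3c-2$ means $n \ge (3N-2)/4$.
It is optimal for $c=2$ and $c=3$, see Section~\ref{sec:examples}.
For $c \ge 5$, the theorem falls short of the conjectured range:
we do not decide the dimensions $2c+1 \le n \le 3c-3$.

\tableofcontents

\section{Tangent spaces and the coindex}

In this section, we set up the notation and list the results from
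projective geometry on which we rely.
General references are~\cite{Laz} and~\cite{Za}.

The ground field is $\C$, and varieties are irreducible.
For a finite dimensional vector space $V$, we write $\PP(V)$ for the space
of its one-dimensional subspaces.
By an {\em embedded manifold}, we mean a smooth closed subvariety
$X \subset \PP(V)$ of dimension $n \ge 1$ and codimension $c \ge 1$
that is not contained in a hyperplane.
Its stabilizer in $\PGL(V)$ is a linear algebraic group, denoted
by $\Lin(X)$.

Let $\hX \subset V$ be the affine cone over $X$.
For $0 \ne x \in \hX$, let $T_x \subset V$ be the tangent space of $\hX$
at $x$. It depends only on $[x] \in X$, and it contains every linear
subspace $L \subset \hX$ with $x \in L$.
The spaces $T_x$ are the fibers of a subbundle $\cT$ of rank $n+1$
of the trivial bundle, so that we have an exact sequence
$$
0 \; \to \; \cT \; \to \; V \otimes \cO_X \; \to \; \cQ \; \to \; 0.
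$$
The quotient $\cQ$ is the normal bundle of $X$ twisted by $\cO_X(-1)$.
Hence, the adjunction formula gives $\det \cQ \cong \omega_X(n+1)$.

\begin{definition}
Let $X \subset \PP(V)$ be an embedded manifold.
\begin{enumerate}
\item[(i)]
We call $X$ {\em subcanonical of coindex $\kappa \in \Z$\/} if
$\det \cQ \cong \cO_X(\kappa)$ holds.
\item[(ii)]
The {\em contact locus\/} of a linear form $0 \ne \varphi \in V^*$ is
the closed set
$$
Z(\varphi) \; := \; \{[x] \in X; \; \varphi(T_x) = 0\}.
$$
\end{enumerate}
\end{definition}

Since $\cQ$ is globally generated, the coindex is never negative.
The first of the following statements is the theorem of Barth and
Larsen~\cite{Lar}.
The other two are Zak's theorems on tangencies and on linear normality,
see~\cite[Chapters~I and~II]{Za} or~\cite[Section~3.4]{Laz}.

\begin{theorem}
\label{classical}
Let $X \subset \PP(V)$ be an embedded manifold.
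\begin{enumerate}
\item[(i)]
If $n \ge c+2$, then $\Pic(X)$ is freely generated by $\cO_X(1)$.
\item[(ii)]
Every contact locus satisfies $\dim Z(\varphi) \le c-1$.
\item[(iii)]
If $n \ge 2c-1$, then $V^* \to \Gamma(X,\cO_X(1))$ is an isomorphism.
\end{enumerate}
\end{theorem}

Moreover, we need Mori's results~\cite{Mo} on rational curves,
see also~\cite[II.1 and~V.1]{Ko}.

\begin{theorem}
\label{mori}
Let $X$ be a Fano manifold of dimension $n$, and let $p \in X$.
\begin{enumerate}
\item[(i)]
There is a rational curve $C \subset X$ through $p$ with
$-K_X \cdot C \le n+1$.
\item[(ii)]
The space of morphisms $\PP^1 \to X$ sending $0$ to $p$ has dimension
at least $\deg f^*(-K_X)$ at each of its points $f$.
\end{enumerate}
\end{theorem}

\section{Coindex and automorphisms}

In this section, we state the two estimates for the coindex and
deduce the main results from them.
Neither estimate requires the codimension to be small.

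\begin{theorem}
\label{upper}
Let $X \subset \PP(V)$ be an embedded manifold, subcanonical of
coindex~$\kappa$.
If $\Lin(X)$ is infinite, then we have $\kappa \le c$, and
equality holds only if $X$ is a quadric hypersurface.
\end{theorem}

The proof is given in Section~\ref{sec:upper}.
The second estimate, proved in Section~\ref{sec:lower}, involves no
group action.

\begin{theorem}
\label{lower}
Let $X \subset \PP(V)$ be an embedded manifold, subcanonical of
coindex~$\kappa$.
If $\kappa < c$, then we have $n \le 2\kappa + c - 1$.
\end{theorem}

Together, they give the finiteness statement announced in the abstract.

\begin{theorem}
\label{finite}
Let $X \subset \PP(V)$ be an embedded manifold with $c \ge 2$ and
$n \ge 3c-2$.
Then $\Aut(X)$ is finite, and every global vector field on $X$ is zero.
\end{theorem}

\begin{proof}
We have $n \ge c+2$ and $n \ge 2c-1$.
By Theorem~\ref{classical}~(i), the manifold $X$ is subcanonical, and its
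automorphisms preserve $\cO_X(1)$.
By Theorem~\ref{classical}~(iii), they all come from $\Lin(X)$.
If this group were infinite, then Theorem~\ref{upper} would give
$\kappa \le c-1$, and Theorem~\ref{lower} would give $n \le 3c-3$.
So $\Aut(X)$ is finite.
The global vector fields form its Lie algebra, and hence they vanish.
\end{proof}

\begin{corollary}
\label{hartshorne}
Let $X \subset \PP^N$ be a smooth variety of dimension $n \ge 3$ and
codimension $c$ such that $\Aut(X)$ is infinite.
Assume $n \ge 3c-2$, or $c \le 4$ and $n \ge 2c+1$.
Then $X$ equals its linear span or is a quadric hypersurface in it.
\end{corollary}

\begin{proof}
The assumptions persist when $c$ decreases.
Thus, we may assume that $X$ spans $\PP^N$ and that $c \ge 1$ holds.
In all cases, we have $n \ge c+2$ and $n \ge 2c-1$.
As before, $X$ is subcanonical and $\Lin(X)$ is infinite.
If $c = 1$, then $\kappa = \deg(X)-1$ holds, and Theorem~\ref{upper}
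shows that $X$ is a quadric.

For $c \ge 2$, the only case not excluded by Theorem~\ref{finite} is
$c=4$ and $n=9$.
Here, Theorems~\ref{upper} and~\ref{lower} force $\kappa = 3$.
So $X$ is a Fano manifold of index $n-2$ whose Picard group is generated
by the very ample sheaf $\cO_X(1)$.
The genus $g$ of such a manifold satisfies
$\dim \Gamma(X,\cO_X(1)) = n+g-1$, and linear normality gives $g = 6$.
By Mukai's classification~\cite{Mu}, these manifolds have dimension at
most six if their genus is six. This contradicts $n=9$.
\end{proof}

\section{Linear incidence varieties}

The case of equality in Theorem~\ref{upper} will produce a subvariety of
a product of two projective spaces which is a family of linear
subspaces over each factor.
This section shows that it must be a divisor.
The statement is essentially a special case of Sato's classification
of varieties with two projective bundle structures over projective
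spaces~\cite{Sa}; we include a direct proof.

\begin{lemma}
\label{incidence}
Let $A$ and $B$ be nonzero vector spaces of finite dimension, and
consider exact sequences of vector bundles on $\PP(A)$ and $\PP(B)$,
respectively:
$$
0 \to \cK \to B \otimes \cO_{\PP(A)} \to \cE \to 0,
\qquad
0 \to \cL \to A \otimes \cO_{\PP(B)} \to \cF \to 0.
$$
Suppose that $\cE$ and $\cF$ have the same rank $c \ge 1$, that
$\det \cE \cong \cO_{\PP(A)}(c)$ holds, and that $v \in \cK_u$ implies
$u \in \cL_v$ for all nonzero $u \in A$ and $v \in B$.
Then we have $c=1$.
\end{lemma}

\begin{proof}
Set $a := \dim \PP(A)$ and $b := \dim \PP(B)$.
If $a=0$, then the second sequence gives $c = 1$.
So, let $a \ge 1$.
Then $\cE$ is nontrivial; hence, $\cK \ne 0$ and $b \ge c$ hold.
By assumption, $\PP(\cK)$ is contained in $\PP(\cL)$, both viewed inside
$\PP(A) \times \PP(B)$.
In particular, $\cL \ne 0$ and $a \ge c$ hold.
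Both varieties are smooth of dimension $a+b-c$.
Thus, they coincide, and we denote them by~$I$.

The variety $I$ is the zero scheme of the tautological section of
$\cE \boxtimes \cO(1)$, and also of that of $\cO(1) \boxtimes \cF$.
Let $h$ and $k$ be the hyperplane classes of $\PP(A)$ and $\PP(B)$.
For $0 \le i \le c$, define integers $e_i$ and $f_i$ by
$c_i(\cE) = e_ih^i$ and $c_i(\cF) = f_ik^i$.
Then the class of $I$ is
\begin{equation}
\label{class}
[I]
\; = \; \sum_{i=0}^c e_i h^i k^{c-i}
\; = \; \sum_{i=0}^c f_i h^{c-i} k^i.
\end{equation}
Comparing the coefficients of $h^c$ yields $e_c = f_0 = 1$.
If $b = c$, then $\cK$ is the line bundle $\cO(-c)$, and the total Chern
class of $\cE$ is $(1-ch)^{-1}$.
This gives $1 = e_c = c^c$, and we are done.

Now let $b > c$. We first observe that none of $e_0, \ldots, e_c$ is zero.
Indeed, $\cE$ is globally generated.
So, for $i \ge 1$, the locus where $c-i+1$ general sections are dependent
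is empty or of pure codimension $i$, and it represents $c_i(\cE)$.
If $e_i = 0$, then this locus is empty; hence, $\cE$ has a nowhere
vanishing section, contradicting $e_c = 1$.

The two descriptions of the normal bundle of $I$ show that $\cE(-1)$
and $\cF(-1)$ have isomorphic pullbacks to $I$.
Write their Chern classes as $e'_ih^i$ and $f'_ik^i$.
For $1 \le i \le c$, we obtain
$$
e'_i \, h^i \cdot [I] \; = \; f'_i \, k^i \cdot [I].
$$
Multiplying by $h^{a+1-i}k^{b-c-1}$ and using~\eqref{class} gives
$0 = f'_i e_{i-1}$, and thus $f'_i = 0$.
Multiplying instead by $h^{a-i}k^{b-c}$ then gives $e'_i = 0$.
Consequently, the total Chern classes of $\cK$ and $\cL$ are
$(1+h)^{-c}$ and $(1+k)^{-c}$.
In particular, $c_a(\cK)$ and $c_b(\cL)$ are nonzero.
Chern classes vanish above the rank, and so we have
$$
a \; \le \; b+1-c,
\qquad
b \; \le \; a+1-c.
$$
Adding these inequalities yields $c \le 1$.
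\end{proof}

\section{Proof of Theorem~\ref{upper}}
\label{sec:upper}

In this section, $X \subset \PP(V)$ is an embedded manifold,
subcanonical of coindex~$\kappa$, and $\Lin(X)$ is infinite.

\begin{proof}[Proof of Theorem~\ref{upper}]
We proceed in four steps.
The first one puts multiplicative and additive actions on the same
footing, and the second one proves the inequality.
The last two reduce the case of equality to Lemma~\ref{incidence}.

\begin{step}
\label{family}
There are nonzero endomorphisms $\alpha, \beta$ of $V$ with
$\alpha\beta = \beta\alpha = 0$, an integer $\delta \ge 1$, and
homogeneous polynomials $g(s,t)$ and $g'(s,t)$ of degree $\delta$ with
coefficients in $\mathrm{End}(V)$ having the following properties.
\begin{enumerate}
\item[(a)]
For all but finitely many $[s:t] \in \PP^1$, the map $g(s,t)$ is
invertible and preserves $\hX$, and $g'(s,t)$ is a nonzero multiple of
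its inverse.
\item[(b)]
At each of the remaining points, the pair $(g,g')$ equals
$(\alpha,\beta)$ or $(\beta,\alpha)$, up to a nonzero factor in each entry.
Both of these pairs occur.
\end{enumerate}
\end{step}

The stabilizer of $\hX$ in $\SL(V)$ is a linear algebraic group of
positive dimension.
Hence, it contains a copy of the multiplicative or of the additive group.

In the multiplicative case, we twist the action by a character such
that its lowest weight on $V$ becomes zero; the cone $\hX$ stays invariant.
Let $\delta \ge 1$ be the highest weight, let $\pi_i$ be the projection
onto the space of weight $i$, and set
$$
g := \sum_{i=0}^\delta s^{\delta-i}t^i \pi_i,
\qquad
g' := \sum_{i=0}^\delta s^i t^{\delta-i} \pi_i,
\qquad
\alpha := \pi_\delta,
\qquad
\beta := \pi_0.
$$
Then (a) holds for $st \ne 0$, and (b) holds at $[0:1]$ and $[1:0]$.

In the additive case, the group consists of the maps $\exp(t\xi)$ with a
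nilpotent $\xi \ne 0$.
Let $\delta \ge 1$ be maximal with $\xi^\delta \ne 0$, and set
$$
g := \sum_{i=0}^\delta s^{\delta-i}t^i \, \frac{\xi^i}{i!},
\qquad
g'(s,t) := g(s,-t),
\qquad
\alpha := \beta := \xi^\delta.
$$
Then (a) holds for $s \ne 0$, and (b) holds at $[0:1]$, where the two
pairs coincide.

\begin{step}
\label{degree}
We have $\kappa \le c$.
\end{step}

Let $U \subset \hX$ be the open set of all $x$ with $\alpha x \ne 0$ and
$\beta x \ne 0$.
It is nonempty, because $\hX$ is irreducible and spans $V$.
Fix $x \in U$.
By Step~\ref{family}, the vector $g(s,t)x$ is nonzero for all
$(s,t) \ne (0,0)$.
Thus, we obtain a morphism
$$
f \colon \PP^1 \; \to \; X,
\quad
[s:t] \; \mapsto \; [g(s,t)x],
\qquad \text{with} \quad
f^*\cO_X(1) \; \cong \; \cO_{\PP^1}(\delta).
$$
View $g'$ as a bundle map
$V \otimes \cO_{\PP^1} \to V \otimes \cO_{\PP^1}(\delta)$.
At the points as in~(a), we have $T_{gx} = gT_x$, and hence
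$g'T_{gx} = T_x$.
By continuity, $g'$ sends $f^*\cT$ into $T_x \otimes \cO_{\PP^1}(\delta)$
everywhere.
So it induces a map of vector bundles of rank $c$:
$$
\psi \colon f^*\cQ \; \to \; (V/T_x) \otimes \cO_{\PP^1}(\delta).
$$
This map is bijective at the points as in~(a).
Therefore, $\det\psi$ is a nonzero section of a line bundle of degree
$(c-\kappa)\delta$, and $\kappa \le c$ follows.

\begin{step}
\label{spaces}
From now on, assume $\kappa = c$, and set $A := \alpha(V)$ and
$B := \beta(V)$.
Then $A$ and $B$ are contained in $\hX$.
Moreover, the spaces
$$
\cK_u \; := \; \beta(T_u) \; \subset \; B,
\qquad
\cL_v \; := \; \alpha(T_v) \; \subset \; A,
$$
where $0 \ne u \in A$ and $0 \ne v \in B$, form subbundles on $\PP(A)$
and $\PP(B)$, whose quotients are the respective restrictions of $\cQ$.
\end{step}

For every $x \in U$, the section $\det\psi$ of Step~\ref{degree} now has
no zeroes.
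Looking at the points as in~(b), we see that $\alpha x$ and $\beta x$
belong to $\hX$, and that we have induced bijections
$$
\beta \colon V/T_{\alpha x} \; \to \; V/T_x,
\qquad
\alpha \colon V/T_{\beta x} \; \to \; V/T_x.
$$
Their surjectivity and injectivity mean
\begin{equation}
\label{bijective}
T_x + B \; = \; T_x + A \; = \; V,
\qquad
T_{\alpha x} \; = \; \beta^{-1}(T_x),
\qquad
T_{\beta x} \; = \; \alpha^{-1}(T_x).
\end{equation}
Since $\alpha$ annihilates $B$, we obtain $\alpha(T_x) = A$.
So the map $\alpha \colon U \to A$ is a submersion, and $\alpha(U)$ is
open and dense in $A$.
This implies $A \subset \hX$.

By~\eqref{bijective}, we have $\ker(\beta) \subset T_u$ for all
$u \in \alpha(U)$.
This is a closed condition, and hence it holds for all nonzero $u \in A$.
Consequently, $\beta$ induces isomorphisms $V/T_u \to B/\cK_u$.
This proves the claims on $A$ and $\cK$.
Those on $B$ and $\cL$ follow by exchanging $\alpha$ and $\beta$.

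\begin{step}
For nonzero $u \in A$ and $v \in B$, the relation $v \in \cK_u$ implies
$u \in \cL_v$.
\end{step}

The condition $u \in \cL_v$ is closed, and the part of $\PP(\cK)$ lying
over a dense open subset of $\PP(A)$ is dense.
Thus, we may assume $u = \alpha x$ with $x \in U$.
Consider
$$
F \; := \; U \cap (x+B).
$$
By~\eqref{bijective}, this intersection is transversal at each $y \in F$.
Moreover, $\alpha(B) = 0$ gives $\alpha y = u$.
Hence, $F$ is smooth, and its tangent space at $y$ is
$$
T_y \cap B
\; = \; \beta(\beta^{-1}(T_y))
\; = \; \beta(T_{\alpha y})
\; = \; \cK_u.
$$
This space does not depend on $y$.
So the projection $F \to V/\cK_u$ has zero differential and is locally
constant.
It follows that the component of $F$ through $x$ lies in $x+\cK_u$, where
it is dense for dimension reasons.
Since $\hX$ is a closed cone, it contains the linear subspace
$\C x + \cK_u$.
For $0 \ne v \in \cK_u$, this subspace passes through $v$ and thus lies
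in $T_v$.
We obtain $x \in T_v$, and hence $u = \alpha x \in \cL_v$, as claimed.

\medskip

To finish the proof, note that the restriction of $\cQ$ to $\PP(A)$ has
determinant $\cO(\kappa) = \cO(c)$.
Thus, Lemma~\ref{incidence} applies and gives $c=1$.
So $X$ is a hypersurface, and its degree is $\kappa+1 = 2$.
\end{proof}

\section{Proof of Theorem~\ref{lower}}
\label{sec:lower}

In this section, we count the pairs consisting of a line through a given
point and a hyperplane tangent along that line.
Relating lines to contact loci is a familiar technique from Ein's work on
dual varieties~\cite{Ein}, and the lines through a point are the main
tool of~\cite{IR}.
Here, the hyperplanes need not be general points of the dual variety,
and no equations of $X$ enter.

\begin{proof}[Proof of Theorem~\ref{lower}]
Suppose, to the contrary, that $\kappa < c$ and $n \ge 2\kappa+c$ hold.
We have $\omega_X \cong \cO_X(-r)$ with $r := n+1-\kappa$, and $2r > n+1$.
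In particular, $X$ is a Fano manifold.
Fix a point $p = [x] \in X$, and let $M$ be the closed subset of the
Grassmannian formed by the lines $\ell \subset X$ through $p$.
The curve provided by Theorem~\ref{mori}~(i) has degree at most
$(n+1)/r < 2$; so $M$ is nonempty.
The parametrizations of a given line sending $0$ to $p$ form a
two-dimensional family.
Hence, Theorem~\ref{mori}~(ii) gives
$$
\dim M \; \ge \; r-2 \; = \; n-1-\kappa.
$$

Let $\ell \in M$.
The bundle $\cQ\vert_\ell$ is globally generated.
Thus, it is a sum of $c$ line bundles whose degrees are nonnegative and
add up to $\kappa$.
At least $c-\kappa$ of these summands are trivial, and therefore
$$
\dim \Gamma(\ell,\cQ^*\vert_\ell) \; \ge \; c-\kappa \; \ge \; 1.
$$
Via $\cQ^* \subset V^* \otimes \cO_X$, the sections of $\cQ^*\vert_\ell$
are the linear forms on $V$ that vanish on $T_y$ for all $[y] \in \ell$.
In particular, they belong to the $c$-dimensional annihilator
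$T_x^\perp \subset V^*$.

Now consider the closed set
$$
J \; := \;
\{(\ell,[\varphi]) \in M \times \PP(T_x^\perp); \; \ell \subset Z(\varphi)\}.
$$
As just seen, every fiber of $J \to M$ is nonempty and of dimension at
least $c-\kappa-1$.
This gives $\dim J \ge n+c-2\kappa-2$.
Since $\PP(T_x^\perp)$ has dimension $c-1$, the fiber of $J$ over some
point $[\varphi]$ has dimension at least $n-2\kappa-1$.
The lines of this fiber lie in $Z(\varphi)$, and any two of them meet
only in $p$. We conclude
$$
\dim Z(\varphi) \; \ge \; n - 2\kappa \; \ge \; c.
$$
This contradicts Theorem~\ref{classical}~(ii).
\end{proof}

\section{Examples}
\label{sec:examples}

In this section, we test the hypotheses of our results and describe the
cases that they leave open.

\begin{example}[Complete intersections]
A smooth complete intersection of positive dimension and multidegree
$(d_1,\ldots,d_c)$, with all $d_i \ge 2$, is subcanonical of coindex
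$\sum (d_i-1) \ge c$.
Thus, Theorem~\ref{upper} recovers, over $\C$, the known fact
that its group of projective automorphisms is finite unless it is a
quadric, compare~\cite{Be}.
\end{example}

\begin{example}[Homogeneous varieties]
The Segre threefold $\PP^1 \times \PP^2 \subset \PP^5$ and the
Grassmannian $\Gr(2,5) \subset \PP^9$ both have $n = 3c-3$.
Hence, the bound of Theorem~\ref{finite} cannot be lowered for
$c=2$ or $c=3$.
The spinor variety of dimension ten in $\PP^{15}$ has $c = 5$ and
$\kappa = 3$.
Like $\Gr(2,5)$, it satisfies $n = 2\kappa+c-1$ and so attains the bound
of Theorem~\ref{lower}.
\end{example}

\begin{example}[Isolated singularities]
For $m \ge 2$, consider the intersection of two quadrics
$$
X \; := \;
V\Bigl(\sum_{i=0}^m x_iy_i, \; \sum_{i=0}^m i \, x_iy_i\Bigr)
\; \subset \; \PP^{2m+1}.
$$
It is invariant under the $\C^*$-action $t \cdot [x:y] = [tx:y]$, and it
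is singular only at the $2m+2$ coordinate points.
So Theorem~\ref{finite} does not extend to varieties with isolated
singularities, however large their dimension is.
\end{example}

\begin{remark}
Let $X$ be an embedded manifold with $n \ge 2c+1$ and infinite
automorphism group, and suppose that $X$ is not a quadric.
According to Theorems~\ref{upper} and~\ref{lower} and
Corollary~\ref{hartshorne}, it is a Fano manifold of Picard number one with
$$
c \; \ge \; 5,
\qquad
\frac{n+1-c}{2} \; \le \; \kappa \; \le \; c-1.
$$
Hartshorne's conjecture predicts that there is no such $X$.
The first values not excluded by our results are $c=5$, $\kappa=4$ and
$n \in \{11,12\}$.
\end{remark}

\end{document}
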